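\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\lls}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dotp}[1]{\langle#1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{unthm}{Theorem}

\title{The Helly Number for Line Transversals\\ to Disjoint Unit Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge 3$ a family of pairwise disjoint unit balls
in $\R^d$ has a line transversal if every $4d-4$ of its members have one,
and that $4d-4$ cannot be replaced by a smaller number. This determines the
Helly number in Danzer's problem of 1957, previously known only up to a
factor of about two. We also prove that an ordered family of disjoint balls
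of arbitrary radii has a line transversal if every $2d-1$ members have one
that respects the order. This constant is optimal as well.
\end{abstract}

\section{Introduction}

Let $\F$ be a finite family of closed balls in $\R^d$. A line meeting all
of them is a \emph{line transversal}, or simply a \emph{transversal},
to~$\F$. A classical question of geometric transversal theory is whether
the existence of such a line can be decided by looking at small
subfamilies. The \emph{Helly number} $\tau_d$ is the least $k$ such that a
family of pairwise disjoint congruent balls in $\R^d$ has a transversal
whenever each subfamily of size at most $k$ has one. The planar case was
settled by Danzer~\cite{Danzer}.

\begin{unthm}[Danzer, 1957]
$\tau_2=5$.
\end{unthm}

Danzer conjectured that $\tau_d$ is finite for all $d$, and asked whether
it increases strictly with~$d$. Holmsen, Katchalski and Lewis~\cite{HKL}
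proved $\tau_3\le 46$, and Cheong, Goaoc and Na~\cite{CGN} lowered this
to~$18$. A bound in all dimensions was obtained in~\cite{CGHP}.

\begin{unthm}[Cheong--Goaoc--Holmsen--Petitjean, 2008]
$\tau_d\le 4d-1$.
\end{unthm}

Colin de Verdi\`ere, Ginot and Goaoc~\cite{CGG} improved this to $4d-2$
for $d\ge6$. The best lower bound so far comes from~\cite{CGH}.

\begin{unthm}[Cheong--Goaoc--Holmsen, 2009]
$\tau_d\ge 2d-1$ for every $d\ge3$.
\end{unthm}

In three dimensions, for instance, these results leave $5\le\tau_3\le 11$.
Our main result improves both bounds and closes the gap.

\begin{theorem}\label{thm:main}
For every $d\ge3$ we have $\tau_d=4d-4$. Moreover, for every $n\ge 4d-4$
there is a family of $n$ disjoint congruent balls in $\R^d$ that has no
transversal, although every $4d-5$ of its members have one.
\end{theorem}

In particular $\tau_3=8$, and $\tau_d$ is strictly increasing for $d\ge2$.

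The upper bound rests on a sharp version of Hadwiger's transversal
theorem~\cite{Hadwiger} for balls. An \emph{ordered transversal} to a
linearly ordered family of disjoint balls is a directed line that meets
them in the given order. Subfamilies always carry the induced order.

\begin{theorem}\label{thm:hadwiger}
Let $\F$ be a finite ordered family of disjoint balls of arbitrary radii in
$\R^d$, $d\ge2$. If every subfamily of size at most $2d-1$ has an ordered
transversal, then $\F$ has a transversal.
\end{theorem}

This was known with $2d$ in place of $2d-1$~\cite{BGP,CGHP}, and it is false
with $2d-2$~\cite{CGH}. The remaining case was left open in~\cite{CGH}, and
the question is raised again in~\cite{MS}.

The number $4d-4$ should be read as $2(2d-1)-2$. It is well known that two
nearly touching balls can be met in either order by nearly parallel
lines~\cite{CGN,HCGY}. We show that each of the two orders can be blocked
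by $2d-3$ further balls, which do not interfere with the other order. As
in~\cite{CGH}, the constraints imposed by these balls are essentially
linear. In place of the compactness argument used there, we choose them
explicitly, so that they prescribe the signs of a polynomial. For the upper
bound we follow the strategy of~\cite{HKL,CGN,CGHP}, which combines a
Hadwiger-type theorem with restrictions on the possible orders. The main
new ingredient is topological: a line pinned by a minimal family of $2d-1$
balls is enclosed by a cycle of lines, each of which meets some of the
balls.

Surveys of geometric transversal theory can be found in~\cite{DGK,HW}.

\section{Existence of large obstructions}\label{sec:lower}

From now on $d\ge3$. An \emph{obstruction} is a finite family of disjoint
unit balls that has no transversal, while all its proper subfamilies have
one. Thus $\tau_d$ is the largest size of an obstruction in $\R^d$.

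\begin{theorem}\label{thm:lower}
There is an obstruction of size $4d-4$ in $\R^d$.
\end{theorem}

\paragraph{Lines and polynomials.}
Write $\R^d=\R\times\R^{d-1}$. A line that is not orthogonal to the first
axis has the form
\[
g(u,w)=\{(x,u+xw)\mid x\in\R\},\qquad u,w\in\R^{d-1}.
\]
Given a point $(x,q)$, put $r=u+xw-q$. The squared distance from $(x,q)$
to $g(u,w)$ is
\begin{equation}\label{eq:dist}
|r|^2-\frac{\dotp{r,w}^2}{1+|w|^2},
\end{equation}
which lies between $|r|^2/(1+|w|^2)$ and $|r|^2$. For the unit ball $X$
centered at $(x,q)$ we therefore have
\begin{equation}\label{eq:meet}
|r|\le1\quad\Longrightarrow\quad g(u,w)\text{ meets }X
\quad\Longrightarrow\quad |r|^2\le 1+|w|^2 .
\end{equation}

We number the coordinates of $\R^{d-1}$ from $0$ to $d-2$ and let
$e=(1,0,\dots,0)\in\R^{d-1}$. To the line $g(u,w)$ we associate the
polynomial
\[
P_{u,w}(x)=\sum_{k=1}^{d-2}(u_k+xw_k)\,x^{2k-2}.
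\]
Its coefficients are $u_1,w_1,\dots,u_{d-2},w_{d-2}$, so it can be any
polynomial of degree at most $2d-5$. For $1\le i\le 2d-3$ let $x_i=5i$ and
\[
n_i=\alpha_i\bigl(1,\ (-1)^i,\ (-1)^ix_i^2,\ \dots,\
(-1)^ix_i^{2d-6}\bigr)\in\R^{d-1},
\]
where $\alpha_i\in(0,1)$ is chosen so that $|n_i|=1$.

\paragraph{The construction.}
Let $\eta,\eps\in(0,1)$, and set $h=\sqrt{1+\eps^2}$ and $s=(1-\eta)\eps$.
The family $\F$ consists of the following $4d-4$ unit balls:
\begin{itemize}
\item $B$ and $C$, centered at $(0,he)$ and $(0,-he)$;
\item $A_i$ and $A_i'$, centered at $(x_i,\,sx_ie-n_i)$ and
$(-x_i,\,sx_ie-n_i)$, for $1\le i\le 2d-3$.
\end{itemize}
The balls $B$ and $C$ are disjoint because $h>1$. Any other two centers
differ by at least $5$ in the first coordinate. The reflection $x\mapsto-x$
fixes $B$ and $C$, exchanges $A_i$ with $A_i'$, and maps $g(u,w)$ to
$g(u,-w)$.

For the ball $A_i$, the vector $r$ in~\eqref{eq:meet} is $n_i+y_i$, where
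$y_i=u+x_i(w-se)$. Hence
\begin{equation}\label{eq:Ai}
\begin{aligned}
|r|^2&=1+2\dotp{n_i,y_i}+|y_i|^2,\\
\dotp{n_i,y_i}&=\alpha_i\bigl(u_0+x_i(w_0-s)+(-1)^iP_{u,w}(x_i)\bigr).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:none}
If $\eps\le\eta\min_i\alpha_i$, then $\F$ has no transversal.
\end{lemma}

\begin{proof}
A transversal meets $B$ and $A_1$, so it has the form $g(u,w)$. By symmetry
we may assume $w_0\ge0$. For $B$ and $C$ we have $r=u\mp he$, and in both
cases the expression~\eqref{eq:dist} is at most~$1$. Averaging these two
inequalities gives
\[
(|u|^2+\eps^2)(1+|w|^2)\le\dotp{u,w}^2+(1+\eps^2)w_0^2 .
\]
Since $\dotp{u,w}^2\le|u|^2|w|^2$ and $w_0^2\le|w|^2$, it follows that
$|u|^2+\eps^2\le w_0^2$. Also, \eqref{eq:meet} applied to $B$ and $C$ gives
$|u|^2+2h|u_0|+h^2\le1+|w|^2$. Thus
\begin{equation}\label{eq:BC}
w_0\ge\eps,\qquad |u|\le|w|,\qquad 2|u_0|\le|w|^2 .
\end{equation}

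There is an index $i$ with $(-1)^iP_{u,w}(x_i)\ge0$, since otherwise
$P_{u,w}$ would change sign $2d-4$ times. For this index,
\eqref{eq:meet} and~\eqref{eq:Ai} give
\[
2\alpha_i\bigl(u_0+x_i(w_0-s)\bigr)+|y_i|^2\le|w|^2 .
\]
By~\eqref{eq:BC} we have $w_0-s\ge\eta\eps$ and $2\alpha_iu_0\ge-|w|^2$,
and so
\begin{equation}\label{eq:contra}
10\,\alpha_i\eta\eps+|y_i|^2\le2|w|^2 .
\end{equation}
If $|w|<2\eps$, then \eqref{eq:contra} yields $10\alpha_i\eta<8\eps$,
contrary to the hypothesis. If $|w|\ge2\eps$, then
\[
|y_i|\ge5|w-se|-|u|\ge4|w|-5\eps\ge\tfrac32|w|,
\]
which contradicts~\eqref{eq:contra}.
\end{proof}

In the next lemma and its proof, the constants hidden in $O(\cdot)$ depend
only on~$d$.

\begin{lemma}\label{lem:some}
If $\eta$ is sufficiently small, and $\eps$ is sufficiently small in terms
of $\eta$, then for every $X\in\F$ the family $\F\setminus\{X\}$ has a
transversal $g(u,w)$ with $|u|+|w|=O(\eps)$.
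\end{lemma}

\begin{proof}
Suppose first that $X\in\{B,C\}$. The line $g((h-1)e,0)$ meets $B$, and the
line $g(-(h-1)e,0)$ meets $C$. For these lines $y_i=te$ with
$t=\pm(h-1)-sx_i$. As $h-1\le\eps^2/2$, we have $-2\alpha_i\le t\le0$ for
small $\eps$, and so $|n_i+y_i|^2=1+2\alpha_it+t^2\le1$. Both lines
therefore meet every $A_i$ and, by symmetry, every~$A_i'$.

By symmetry it remains to treat $X=A_j$. Let $Q$ be the polynomial of
degree at most $2d-5$ such that $(-1)^iQ(x_i)=-3x_i$ for the $2d-4$ indices
$i\ne j$. Define $u$ and $w$ by
\[
u_0=0,\qquad w_0=(1+\eta)\eps,\qquad P_{u,w}=\eta\eps\,Q .
\]
Then $u=O(\eta\eps)$ and $w=\eps e+O(\eta\eps)$. We check that $g(u,w)$
meets all balls other than $A_j$.

For $A_i$ with $i\neq j$, we have $w_0-s=2\eta\eps$ and $y_i=O(\eta\eps)$.
By~\eqref{eq:Ai},
\[
|r|^2=1-2\alpha_ix_i\eta\eps+O(\eta^2\eps^2)<1 .
\]
The line $g(u,w)$ meets $A_i'$ if and only if $g(u,-w)$ meets $A_i$. For
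the latter line $y_i=-2x_i\eps e+O(\eta\eps)$, and so
\[
|r|^2=1-4\alpha_ix_i\eps+O(\eta\eps+\eps^2)<1 .
\]
Finally, for $B$ and $C$ we have $r=u\mp he$, hence
\[
|r|^2=1+\eps^2+O(\eta^2\eps^2),\qquad
\dotp{r,w}=\mp(1+\eta)\eps+O(\eps^2).
\]
The squared distance~\eqref{eq:dist} is thus
$1-\eps^2\bigl(2\eta+O(\eta^2+\eps)\bigr)<1$.
\end{proof}

Lemmas~\ref{lem:none} and~\ref{lem:some} prove Theorem~\ref{thm:lower}.

\section{Ordered transversals and enclosed lines}\label{sec:hadwiger}

In this section we prove Theorem~\ref{thm:hadwiger}. The case $d=2$ is
contained in Hadwiger's theorem~\cite{Hadwiger}, so we keep the assumption
$d\ge3$. The balls may now have different radii.

\paragraph{Cones of directions.}
Let $c(A)$ denote the center of a ball $A$. A line with direction $v$ that
meets two disjoint balls $A$ and $B$ meets $A$ first if and only if
$\dotp{v,c(B)-c(A)}>0$.

Let $\lls$ be the space of directed lines in $\R^d$. It is a vector bundle
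over the sphere of directions $\s^{d-1}$, with fiber $v^\perp$ over $v$, and
it is a manifold of dimension
\[
m=2d-2 .
\]
For $W\subseteq\s^{d-1}$, let $\lls_W$ be the set of lines with direction
in $W$. By a \emph{cap} we mean an open spherical cap smaller than a
hemisphere.

A transversal is \emph{strict} if it meets the interior of each ball. For
an ordered family $\G$ of disjoint balls, let $K(\G)\subseteq\s^{d-1}$ be
the set of directions of its ordered transversals, and let
$U(\G)\subseteq\lls$ be the open set of its strict ordered transversals.
For a single ball we write $U(Y)$ instead of $U(\{Y\})$. We use the
following result~\cite[Theorem~1]{BGP}; for congruent balls see
also~\cite[Proposition~4]{CGHP}.

\begin{unthm}[Borcea--Goaoc--Petitjean, 2008]
If $\G$ is an ordered family of at least two disjoint balls in $\R^d$, then
$K(\G)$ is a strictly convex subset of $\s^{d-1}$.
\end{unthm}

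Here $K(\G)$ lies in an open hemisphere, and strict convexity means that
the open arc between any two of its points lies in its interior. The next
two lemmas collect consequences that are essentially
in~\cite[Sections~3 and~4]{CGHP}. We include proofs valid for arbitrary
radii.

\begin{lemma}\label{lem:basic}
Let $\G$ be an ordered family of at least two disjoint balls.
\begin{enumerate}
\item[(i)] The set of directions of the lines in $U(\G)$ is the interior of
$K(\G)$.
\item[(ii)] If $U(\G)=\emptyset$, then $\G$ has at most one ordered
transversal.
\item[(iii)] If $U(\G)\ne\emptyset$, then every ordered transversal to $\G$
is a limit of strict ones.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in K(\G)$, the transversals with direction $v$ are all ordered. They
correspond to the points of the intersection $D_v$ of the projections of
the balls on $v^\perp$, and the strict ones correspond to the interior of
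$D_v$. The convex set $D_v$ either has nonempty interior or is a single
point.

(i) The directions of $U(\G)$ form an open subset of $K(\G)$. Conversely,
suppose that $D_v$ is a point. By Helly's theorem in $v^\perp$, there are
at most $d$ balls whose open projections have no common point. Their
centers lie in a hyperplane. Let $\nu$ be a unit normal to it with
$\dotp{v,\nu}\ge0$, and put $v_t=(v+t\nu)/|v+t\nu|$ for $t>0$. For any two
of these centers $a$ and $b$ we have
\[
|\dotp{v_t,b-a}|=\frac{|\dotp{v,b-a}|}{|v+t\nu|}<|\dotp{v,b-a}| .
\]
So there is $\kappa\in(0,1)$ such that each distance between these centers
projected along $v$ is at most $\kappa$ times the corresponding distance
along $v_t$. Kirszbraun's theorem~\cite{Kirszbraun} states that finitely
many closed balls with a common point still have one after their centers
are rearranged without increasing any distance. If $v_t\in K(\G)$, it
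follows that the projections along $v$ of the chosen balls have a common
point even after their radii are multiplied by $\kappa$. This is a
contradiction. Hence $v_t\notin K(\G)$ for all $t>0$, and $v$ is not
interior to $K(\G)$.

(ii) By (i) and strict convexity, $K(\G)$ contains at most one direction
$v$, and $D_v$ is then a point.

(iii) Consider an ordered transversal with direction $v$. The claim is
clear if $D_v$ has interior points, so let $D_v$ be a point. By (i) and
convexity, there are lines in $U(\G)$ whose directions tend to $v$. A
subsequence converges to a transversal with direction $v$, and there is
only one such transversal.
\end{proof}

\begin{lemma}\label{lem:contractible}
Let $W$ be a cap or all of $\s^{d-1}$. If $\G$ is an ordered family of at
least two disjoint balls, then $U(\G)\cap\lls_W$ is empty or contractible.
For a single ball $Y$, the set $U(Y)\cap\lls_W$ is homotopy equivalent
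to~$W$.
\end{lemma}

\begin{proof}
In both cases we have an open subset of the vector bundle $\lls$ with
convex fibers. A partition of unity gives a continuous section over its set
of directions, and the subset retracts onto this section linearly in each
fiber. The set of directions is $W$ in the second case. In the first case
it is the intersection of $W$ with the interior of $K(\G)$, which is
convex.
\end{proof}

\paragraph{Critical families.}
Call an ordered family $\G$ of disjoint balls \emph{critical} if it has an
ordered transversal but no strict one, while every proper subfamily has a
strict ordered transversal. Such a family has at least three members. By
Lemma~\ref{lem:basic}(ii) its ordered transversal $\ell$ is unique.
Moreover, $\ell$ is tangent to every $Y\in\G$. Indeed, if $\ell$ met the
interior of $Y$, then Lemma~\ref{lem:basic}(iii) would give a line of
$U(\G\setminus\{Y\})$ close to $\ell$, and this line would lie in $U(\G)$.
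In the terminology of~\cite{CGH}, the family $\G$ is a minimal pinning
of~$\ell$.

Fix a critical family $\G$ of size $2d-1$, with ordered transversal $\ell$
of direction $v$, and let
\[
N=\bigcup_{Y\in\G}U(Y)\subset\lls .
\]
Note that $\ell\notin N$. Let $\Sigma$ be the boundary of the simplex with
vertex set $\G$. It is a sphere of dimension $m-1$. For a nonempty proper
subfamily $I\subset\G$, let $\Sigma_I$ be the face on which the barycentric
coordinates indexed by $I$ vanish. We call a continuous map
$f\colon\Sigma\to N$ \emph{admissible} if $f(\Sigma_I)\subseteq U(I)$ for
all such~$I$.

Suppose we are given nonempty contractible sets $V_I\subseteq U(I)$ such
that $V_I\subseteq V_J$ whenever $J\subseteq I$. Extending face by face, in
order of increasing dimension, we obtain an admissible map with
$f(\Sigma_I)\subseteq V_I$ for all $I$. In particular, let $W$ be any cap
centered at $v$. The sets $V_I=U(I)\cap\lls_W$ are nonempty by
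Lemma~\ref{lem:basic}(iii) and contractible by
Lemma~\ref{lem:contractible}. So there is an admissible map with values
in~$\lls_W$.

We use homology with coefficients in $\mathbb{Z}/2$, and write $[f]$ for
the image of the fundamental class of $\Sigma$. Since $d\ge3$, we have
$m-1>d-1$, and Lemma~\ref{lem:contractible} gives
\begin{equation}\label{eq:ball}
H_{m-1}(U(Y))=0\qquad\text{for every ball }Y .
\end{equation}

\begin{lemma}\label{lem:homologous}
Any two admissible maps $f,f'$ satisfy $[f]=[f']$ in $H_{m-1}(N)$.
\end{lemma}

\begin{proof}
The $(m-2)$-skeleton of $\Sigma$ consists of the faces $\Sigma_I$ with
$|I|\ge2$, and for these $U(I)$ is contractible. Face by face, we can
therefore construct a homotopy between the restrictions of $f$ and $f'$ to
this skeleton that maps each $\Sigma_I\times[0,1]$ into $U(I)$. For each
$Y\in\G$, the maps $f$, $f'$ and the homotopy together send the boundary of
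$\Sigma_{\{Y\}}\times[0,1]$ into $U(Y)$. The resulting $(m-1)$-cycle bounds
in $U(Y)$ by~\eqref{eq:ball}. When we add these cycles over all $Y$, the
pieces of the homotopy cancel in pairs. Hence $[f]+[f']=0$ in $H_{m-1}(N)$.
\end{proof}

We say that a line $g\in\lls\setminus N$ is \emph{enclosed} if $[f]\ne0$ in
$H_{m-1}(\lls\setminus\{g\})$ for an admissible map $f$. By
Lemma~\ref{lem:homologous}, this does not depend on the choice of~$f$.

\begin{lemma}\label{lem:enclosed}
The line $\ell$ is enclosed.
\end{lemma}

\begin{proof}
Let $W$ be a cap centered at $v$, so small that every transversal to $\G$
with direction in $W$ is ordered. Fix a hyperplane orthogonal to $\ell$,
and describe a line of $\lls_W$ by its direction and by the point where it
crosses this hyperplane. This identifies $\lls_W$ with
$\R^{d-1}\times\R^{d-1}=\R^m$, with $\ell$ at the origin. Let $f$ be an
admissible map with values in $\lls_W$.

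We first show that some line is enclosed. For $Y\in\G$ of radius $r_Y$,
put
\[
\varphi_Y(g)=\max\{0,\ r_Y-\operatorname{dist}(c(Y),g)\},
\]
so that $\varphi_Y(g)>0$ exactly when $g\in U(Y)$. For $g\in N\cap\lls_W$,
at least one of these numbers is positive. At least one of them is zero,
because $U(\G)=\emptyset$. Normalizing their sum to $1$, we obtain the
barycentric coordinates of a continuous map
$\pi\colon N\cap\lls_W\to\Sigma$. Any point $p\in\Sigma$ lies in some facet
$\Sigma_{\{Y\}}$. The $Y$-coordinate of $p$ is then zero, while that of
$\pi(f(p))$ is positive. So $\pi\circ f$ is a map of the sphere $\Sigma$
without fixed points, and has degree $\pm1$. It follows that $[f]\ne0$ in
$H_{m-1}(N\cap\lls_W)$.

By Alexander duality, an $(m-1)$-cycle that does not bound in an open
subset of $\R^m$ has nonzero linking number with some point outside that
subset. So there is a line $g\in\lls_W\setminus N$ such that $f$ is
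homologous in $\lls_W\setminus\{g\}$ to a small sphere around $g$. This
sphere does not bound in $\lls\setminus\{g\}$, since $H_m(\lls)=0$ and the
sequence
\[
H_m(\lls)\longrightarrow H_m(\lls,\lls\setminus\{g\})
\longrightarrow H_{m-1}(\lls\setminus\{g\})
\]
is exact. Thus $g$ is enclosed.

It remains to show that $g=\ell$. If the direction of $g$ is not $v$,
choose a cap $W'$ centered at $v$ that does not contain it. There is an
admissible map with values in the contractible set
$\lls_{W'}\subseteq\lls\setminus\{g\}$, so $g$ is not enclosed, a
contradiction. Hence $g=(0,q)$ in our coordinates. Suppose $q\ne0$. The
projections along $v$ of the open balls of $\G$ are convex, have the origin
on their boundary, and do not contain $q$. They therefore contain no point
$tq$ with $t\ge1$, and the ray $R=\{(0,tq)\mid t\ge1\}$ is disjoint
from~$N$. So $f$ takes its values in $\R^m\setminus R$, which is
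star-shaped and does not contain $g$. Again $g$ is not enclosed, a
contradiction. Hence $g=\ell$.
\end{proof}

\begin{lemma}\label{lem:meets}
Let $\G\cup\{X\}$ be an ordered family of $2d$ disjoint balls, where $\G$
is critical of size $2d-1$ and has ordered transversal $\ell$. If
$(\G\setminus\{Y\})\cup\{X\}$ has an ordered transversal for every
$Y\in\G$, then $\ell$ meets~$X$.
\end{lemma}

\begin{proof}
Suppose that $\ell$ misses $X$. Enlarge $X$ slightly about its center,
keeping it disjoint from $\ell$ and from the balls of $\G$. For each
$Y\in\G$, the given ordered transversal to $(\G\setminus\{Y\})\cup\{X\}$
now meets the interior of $X$. By Lemma~\ref{lem:basic}(iii), applied to
$\G\setminus\{Y\}$, it can be perturbed into a strict ordered transversal
to $(\G\setminus\{Y\})\cup\{X\}$.

For every nonempty proper $I\subset\G$, the set $V_I=U(I\cup\{X\})$ is
therefore nonempty, and it is contractible by
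Lemma~\ref{lem:contractible}. These sets yield an admissible map $f$ with
values in $U(X)\subseteq\lls\setminus\{\ell\}$. By~\eqref{eq:ball} we have
$[f]=0$ in $H_{m-1}(\lls\setminus\{\ell\})$, contradicting
Lemma~\ref{lem:enclosed}.
\end{proof}

\paragraph{Shrinking the balls.}
We finish with the shrinking argument of Hadwiger~\cite{Hadwiger}, used for
balls in~\cite{HKL,CGHP}.

\begin{proof}[Proof of Theorem~\ref{thm:hadwiger}]
For a subfamily $\G$ of size at most $2d-1$, let $t(\G)\in[0,1]$ be the
least $t$ such that $\G$ still has an ordered transversal after all radii
are multiplied by $t$. The minimum exists because the ordered transversals
to $\G$ form a nonempty compact set. Let $t^*$ be the largest of the
numbers $t(\G)$. If $t^*=0$, then any three centers are collinear, and a
line through all the centers is a transversal.

Otherwise, choose an inclusion-minimal $\G$ with $t(\G)=t^*$, and multiply
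all radii by $t^*$. Every subfamily of size at most $2d-1$ still has an
ordered transversal, and $\G$ is now critical. Let $\ell$ be its unique
ordered transversal, and let $X\in\F\setminus\G$. If $|\G|\le2d-2$, then
$\G\cup\{X\}$ has an ordered transversal, which must be $\ell$. If
$|\G|=2d-1$, then $\ell$ meets $X$ by Lemma~\ref{lem:meets}. So $\ell$ is a
transversal to~$\F$.
\end{proof}

\section{Consequences}\label{sec:upper}

\paragraph{Two transversals to the same balls.}
We return to unit balls, and need three known facts. The first
is~\cite[Lemma~7]{CGN}. The other two are due to Ha, Cheong, Goaoc and
Yang~\cite{HCGY}. The second is part of their Distance Lemma, and the third
is their Lemma~6, applied to the cylinders of radius one around the two
lines.

\begin{lemma}[\cite{CGN,HCGY}]\label{lem:known}
The following hold for disjoint unit balls in $\R^d$.
\begin{enumerate}
\item[(a)] If a directed line meets $A,B,C$ in this order, then its
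direction makes an angle less than $\pi/4$ with $c(C)-c(A)$.
\item[(b)] If a directed line meets $A,B,C,D$ in this order, then
$|c(A)-c(D)|>|c(B)-c(C)|$.
\item[(c)] Two undirected lines that meet the same seven balls make an
angle of at most $\pi/4$.
\end{enumerate}
\end{lemma}

Two directed lines \emph{disagree} on a pair of balls if they meet these
balls in opposite orders. The following consequence is in the spirit
of~\cite{CGN,HCGY}.

\begin{lemma}\label{lem:onepair}
Let $\ell$ and $\ell'$ be directed transversals to a family of disjoint
unit balls. If their directions make an angle of at most $\pi/4$, then they
disagree on at most one pair.
\end{lemma}

\begin{proof}
If $\ell$ meets $A,B,C$ in this order, then by (a) the direction of $\ell'$
makes an acute angle with $c(C)-c(A)$, and so $\ell'$ meets $A$ before $C$.
The lines can therefore disagree only on pairs that are consecutive along
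$\ell$. They cannot disagree on two such pairs $\{A,B\}$ and $\{B,C\}$,
since they would then disagree on $\{A,C\}$. If they disagree on two
disjoint pairs, then these four balls can be labeled so that $\ell$ meets
them in the order $ABCD$ and $\ell'$ in the order $BADC$. By (b), each of
$|c(A)-c(D)|$ and $|c(B)-c(C)|$ then exceeds the other, which is absurd.
\end{proof}

\paragraph{The size of obstructions.}

\begin{theorem}\label{thm:upper}
For $d\ge3$, every obstruction in $\R^d$ has at most $4d-4$ members.
\end{theorem}

\begin{proof}
Suppose that $\F$ is an obstruction of size $n\ge4d-3$. Then $n\ge9$ and
$n\ge2d+3$. For each $X\in\F$, choose a transversal $\ell_X$ to
$\F\setminus\{X\}$. Any two of these lines meet $n-2\ge7$ common balls, so
they make an angle of at most $\pi/4$ by Lemma~\ref{lem:known}(c). Direct
one of them arbitrarily, and direct the others within angle $\pi/4$ of it.
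Any two directions then make an angle of at most $\pi/2$, and hence of at
most $\pi/4$. By Lemma~\ref{lem:onepair}, the lines $\ell_X$ and $\ell_Y$
disagree on at most one pair in $\F\setminus\{X,Y\}$.

A pair $e\subset\F$ is ordered by each of the $n-2$ lines $\ell_X$ with
$X\notin e$. Orient $e$ as the majority of these lines do, breaking ties
arbitrarily. Let $M_e$ be the set of those $X\notin e$ for which $\ell_X$
orders $e$ the other way. We claim that
\begin{equation}\label{eq:minority}
M_e\subseteq f\quad\text{or}\quad M_f\subseteq e
\qquad\text{for any two distinct pairs }e,f .
\end{equation}
Consider the lines $\ell_X$ with $X\notin e\cup f$. There are at least five
of them, and no two disagree on both $e$ and $f$. If two of them disagree
on $f$, then these two agree on $e$. Every other one disagrees with one of
the two on $f$, and so agrees with both on $e$. Hence all these lines agree
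on one of the two pairs, say on $e$. At most two further lines order $e$,
namely those with $X\in f\setminus e$. So the common order is that of the
majority, and $M_e\subseteq f$. This proves~\eqref{eq:minority}. We now
distinguish two cases.

\smallskip
\emph{Case 1: $|M_e|\le2$ for every pair $e$.}
Let $\G\subset\F$ have size at most $2d-1$. We claim that for some
$X\notin\G$ the line $\ell_X$ follows the majority on all pairs of $\G$.
Otherwise, for each $X\notin\G$ there is a pair $e_X\subseteq\G$ with
$X\in M_{e_X}$. There are at least three such $X$, so $e_X\ne e_Y$ for two
of them. But $X\in M_{e_X}\setminus e_Y$ and $Y\in M_{e_Y}\setminus e_X$,
contradicting~\eqref{eq:minority}.

Applied to triples, the claim shows that the majority relation is a linear
order on $\F$. It then shows that every subfamily of size at most $2d-1$
has an ordered transversal. By Theorem~\ref{thm:hadwiger}, $\F$ has a
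transversal, a contradiction.

\smallskip
\emph{Case 2: $|M_f|\ge3$ for some pair $f$.}
By~\eqref{eq:minority}, $M_e\subseteq f$ for every pair $e\ne f$. Let
$\prec_1$ and $\prec_2$ be the two relations that follow the majority on
all pairs other than $f$, and orient $f$ in the two possible ways. For
every $X\notin f$, the line $\ell_X$ orders $\F\setminus\{X\}$ according to
$\prec_1$ or according to $\prec_2$. Each alternative occurs for at least
three balls~$X$.

Both relations are linear orders. Indeed, a triple $T$ that does not
contain $f$ is ordered according to both relations by any $\ell_X$ with
$X\notin T\cup f$. A triple $T$ that contains $f$ has only one member
outside $f$, so for each $i$ it is ordered according to $\prec_i$ by some
$\ell_X$ with $X\notin T$.

Since $\F$ has no transversal, Theorem~\ref{thm:hadwiger} gives, for
$i=1,2$, a subfamily $\G_i$ of size at most $2d-1$ that has no transversal
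in the order $\prec_i$. As $|\G_i\cup f|\le2d+1<n$, there is a ball
$X\notin\G_i\cup f$. If $\G_i$ did not contain $f$, then $\ell_X$ would
meet $\G_i$ in the order $\prec_i$. So $f\subseteq\G_1\cap\G_2$, and
\[
|\G_1\cup\G_2|\le2(2d-1)-2<n .
\]
Choose $X\notin\G_1\cup\G_2$. The line $\ell_X$ meets $\G_1\cup\G_2$ in the
order $\prec_1$ or in the order $\prec_2$, contradicting the choice of
$\G_1$ or of~$\G_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:lower} and~\ref{thm:upper} give $\tau_d=4d-4$. Given
$n>4d-4$, add to the family of Section~\ref{sec:lower} unit balls centered
at $(5i,0)$, for $n-(4d-4)$ distinct integers $i>2d-3$. If $\eps$ is also
small in terms of $n$, the lines of Lemma~\ref{lem:some} meet all the new
balls. Any $4d-5$ members of the enlarged family omit one of the original
balls, and so have a transversal. The whole family has none, by
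Lemma~\ref{lem:none}.
\end{proof}

\section{Final remarks}

The lines meeting a given ball form a compact set, so
Theorems~\ref{thm:main} and~\ref{thm:hadwiger} extend to infinite families.
The formula $4d-4$ fails for $d=2$, where Danzer's value is $5$. The proof
of Theorem~\ref{thm:upper} needs at least nine balls and does not apply
there.

The minimal pinnings of size $2d-1$ in~\cite{CGH} are obtained by a
compactness argument, and an explicit construction is asked for there. The
polynomials of Section~\ref{sec:lower} provide one. For $1\le i\le2d-1$ let
$x_i=5i$, let $n_i$ now be the unit vector in the direction of
$(-1)^i(1,x_i^2,\dots,x_i^{2d-4})$, and take the unit balls centered at
$(x_i,-n_i)$. Then $\dotp{n_i,u+x_iw}$ is a positive multiple of
$(-1)^iP(x_i)$, where $P$ is the polynomial of degree at most $2d-3$ whose
coefficients are the coordinates of $u$ and $w$. The divided difference of
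$P$ at $x_1,\dots,x_{2d-1}$ vanishes and has coefficients of alternating
signs. So $(-1)^iP(x_i)>0$ for some $i$ unless $P=0$. By homogeneity and
compactness, $\max_i\dotp{n_i,u+x_iw}\ge\gamma(|u|+|w|)$ for some
$\gamma>0$, and \eqref{eq:meet} shows that the first axis is an isolated
transversal. If one ball is removed, we can interpolate
$(-1)^iP(x_i)=-\delta$ at the remaining $2d-2$ points, which gives a
transversal for every small $\delta>0$. The pinning is therefore minimal.

Finally, Theorem~\ref{thm:hadwiger} does not assert that the transversal it
provides respects the given order. For congruent balls, this stronger
conclusion is known to hold if every $2d+1$ members have an ordered
transversal~\cite{CGHP}. We have not determined the best constant for that
variant.

\begin{thebibliography}{99}

\bibitem{BGP}
C.~Borcea, X.~Goaoc, and S.~Petitjean.
Line transversals to disjoint balls.
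\emph{Discrete Comput. Geom.} 39 (2008), 158--173.

\bibitem{CGH}
O.~Cheong, X.~Goaoc, and A.~Holmsen.
Lower bounds for pinning lines by balls. arXiv:0906.2924, 2009.
Journal version: Lower bounds to Helly numbers of line transversals to
disjoint congruent balls. \emph{Israel J. Math.} 190 (2012), 213--228.

\bibitem{CGHP}
O.~Cheong, X.~Goaoc, A.~Holmsen, and S.~Petitjean.
Helly-type theorems for line transversals to disjoint unit balls.
\emph{Discrete Comput. Geom.} 39 (2008), 194--212.

\bibitem{CGN}
O.~Cheong, X.~Goaoc, and H.-S. Na.
Geometric permutations of disjoint unit spheres.
\emph{Comput. Geom.} 30 (2005), 253--270.

\bibitem{CGG}
\'E.~Colin de Verdi\`ere, G.~Ginot, and X.~Goaoc.
Helly numbers of acyclic families.
\emph{Adv. Math.} 253 (2014), 163--193.

\bibitem{Danzer}
L.~Danzer.
\"Uber ein Problem aus der kombinatorischen Geometrie.
\emph{Arch. Math.} 8 (1957), 347--351.

\bibitem{DGK}
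L.~Danzer, B.~Gr\"unbaum, and V.~Klee.
Helly's theorem and its relatives.
In \emph{Convexity}, Proc. Sympos. Pure Math. VII, Amer. Math. Soc., 1963,
101--180.

\bibitem{HCGY}
J.-S. Ha, O.~Cheong, X.~Goaoc, and J.~Yang.
Geometric permutations of non-overlapping unit balls revisited.
\emph{Comput. Geom.} 53 (2016), 36--50.
Lemma numbers refer to arXiv:1407.0795.

\bibitem{Hadwiger}
H.~Hadwiger.
\"Uber Eibereiche mit gemeinsamer Treffgeraden.
\emph{Portugal. Math.} 16 (1957), 23--29.

\bibitem{HKL}
A.~Holmsen, M.~Katchalski, and T.~Lewis.
A Helly-type theorem for line transversals to disjoint unit balls.
\emph{Discrete Comput. Geom.} 29 (2003), 595--602.

\bibitem{HW}
A.~Holmsen and R.~Wenger.
Helly-type theorems and geometric transversals.
In \emph{Handbook of Discrete and Computational Geometry}, 3rd edition,
CRC Press, 2017.

\bibitem{Kirszbraun}
M.~D. Kirszbraun.
\"Uber die zusammenziehende und Lipschitzsche Transformationen.
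\emph{Fund. Math.} 22 (1934), 77--108.

\bibitem{MS}
D.~McGinnis and N.~Sadovek.
A necessary and sufficient condition for $k$-transversals.
arXiv:2411.07241, 2024.

\end{thebibliography}

\end{document}
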